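# Distances Avoiding a Failed Vertex in a Planar Digraph in $O(n^{1+\varepsilon})$ Space and Polylogarithmic Query Time

Claude

*Autonomous unpublished manuscript*

## Abstract

A distance sensitivity oracle reports the distance between two given vertices after a given vertex or edge has failed. We show that for every $\varepsilon>0$, every $n$-vertex planar digraph with real edge weights and no negative cycle has an exact oracle of this kind with size $O(n^{1+\varepsilon})$ and polylogarithmic query time. Size $n^{1+o(1)}$ is possible with query time $n^{o(1)}$. Previous oracles with such query times had size $n^{2-o(1)}$. Our oracle is deterministic, is built in polynomial time, and can also output the path.

## 1 Introduction

A *distance sensitivity oracle* for a weighted digraph is a data structure that is given two vertices $s,t$ and a failed vertex or edge $f$. It returns the length of a shortest path from $s$ to $t$ that avoids $f$, or $\infty$ if there is none. Such a path is called a *replacement path*. This is the basic model for routing around a fault without recomputing anything.

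For general digraphs, Demetrescu, Thorup, Chowdhury and Ramachandran [8] gave an oracle of size $O(n^2\log n)$ with constant query time. Bernstein and Karger [2] found a faster construction.

In planar digraphs, far less space suffices when nothing fails. Work based on Voronoi diagrams [4, 7, 11, 14] led to exact distance oracles of size $n^{1+o(1)}$ with polylogarithmic query time [5]. Mozes and Prigan [15] recently showed how to build them in $n^{1+o(1)}$ time.

With one failure, near-linear size and polylogarithmic query time are known for a fixed source [1], for reachability [12], and for $(1+\varepsilon)$-approximate distances [3]. For exact distances between all pairs, Baswana, Lath and Mehta [1] obtained size $\tilde O(n^2/q)$ and query time $\tilde O(q)$ for $1\le q\le\sqrt n$. Charalampopoulos, Mozes and Tebeka [6] reduced the size to $n^{2+o(1)}/q^2$. They asked whether even a single failure can be handled with subquadratic size and polylogarithmic query time. To our knowledge, this has remained open, also for undirected graphs.

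We answer the question with size $O(n^{1+\varepsilon})$, for directed graphs with real weights and for both vertex and edge failures. Another choice of parameters makes both the size and the query time optimal up to a factor $n^{o(1)}$.

Our oracle shares a general framework with Wulff-Nilsen's girth algorithm [18], which builds on Fakcharoenphol and Rao [10]. After passing to reduced costs, one cuts paths at separator vertices and keeps each part as a single edge, to be expanded only on demand. Each separator vertex can then serve as a source, at a cost nearly linear in the size of the separator rather than of the graph. We show that roughly this much space per source covers all failures at once.

We also use several other known ideas:

- point location by centroid search in a dual tree [11];
- recursion on the exteriors of pieces [5];
- tests for the side of an implicitly stored path, which in a different form drive the oracle of [14];
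- crossing numbers defined by a dual spanning tree [16];
- the grouping of failures along paths of a shortest path tree [1].

The main new step is the search in Section 4. It locates a target in a Voronoi diagram that depends on the failure and is never stored.

Section 2 fixes notation and lists the standard facts we need. Section 3 develops a compact representation of paths. Section 4 gives the oracle, and Section 5 extends it to output replacement paths. We close with some remarks in Section 6.

## 2 Definitions and Notation

For a graph $H$, $V_H$ is its vertex set. For a set $U$ of vertices of $G=(V,E)$, $G[U]$ is the induced subgraph, and $N(U)$ is the set of vertices outside $U$ with a neighbour in $U$. Adjacency and connectivity ignore directions. A word holds an $O(\log n)$-bit integer or a real number, and reals are only added, subtracted and compared. The notation $\tilde O$ hides a fixed power of $\log n$.

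**Normal form.** We delete loops and subdivide every edge, so that edge failures become vertex failures. We then replace the weights by non-negative reduced costs. This changes the lengths of all walks from $s$ to $t$ by the same known amount.

Next we add edges until $G$ is a simple plane triangulation in which each edge consists of two opposite *darts*. Each new dart gets a weight $W$ exceeding the total weight of the old ones, so that a distance of at least $W$ means $\infty$. The graph is now 3-connected. We let $n$ denote its number of vertices.

**Crossing numbers.** We write $\gamma+\gamma'$ for the concatenation of two walks and $-\gamma$ for the reversal of a walk. Fix a face $\varphi_\infty$ and a spanning tree of the dual graph. For a face $\varphi$, let $\chi_\gamma(\varphi)$ be the signed number of times that $\gamma$ crosses the dual tree path from $\varphi_\infty$ to $\varphi$. Crossings from right to left count positively.

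If $\Gamma$ is a closed walk, then $\chi_\Gamma(\varphi)-\chi_\Gamma(\psi)$ is the signed number of crossings of $\Gamma$ with *any* curve from $\psi$ to $\varphi$. In particular, if $\Gamma$ is a simple cycle, then $\chi_\Gamma(\varphi)$ tells on which side of it $\varphi$ lies.

**Unique shortest paths.** As in [9], we replace the weight $w(d)$ of each dart by the triple $(w(d),1,\sum_\varphi\chi_d(\varphi))$, ordered lexicographically. Two distinct shortest paths with the same ends would contain two subpaths of equal length that together form a simple cycle. This is impossible, because their third coordinates differ by the number of enclosed faces. So shortest paths are unique, also after darts are deleted or first coordinates are increased.

For $f\ne s$, let $\rho_f(s,t)$ be the shortest path from $s$ to $t$ that does not have $f$ as an internal vertex. We allow $t=f$. We write $\rho_\emptyset(s,t)$ for the shortest path when nothing fails.

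**Tours.** Let $T$ be a rooted spanning tree of $G$. The edges not in $T$ form a spanning tree of the dual, the *cotree*, of maximum degree three. A *corner* is an incidence of a vertex and a face. Walking around $T$ from a corner at the root, we meet every corner and the tail end of every dart once. This linear order is the *tour* of $T$. It has three standard properties:

- The corners and darts at the descendants of a vertex form an interval.
- The corners between the two darts of a non-tree edge are exactly the corners of the faces on one side of its fundamental cycle.
- Two corners or darts can be compared by inspecting the embedding where their root paths part.

**Three facts.** Let $U\subseteq V$.

**(F1)** The sum of $|N(C)|$ over the components $C$ of $G-U$ is $O(|U|)$. This follows from planarity and 3-connectivity. Moreover, if $B$ is a component of $G-C$, then $G[N(C)\cap B]$ is connected. Indeed, the edges between $C$ and $B$ form a dual cycle, and consecutive edges of that cycle share a triangle.

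**(F2)** With $O(|U|)$ words, we can map any face $\varphi$ in $O(\log n)$ time to a face $\varphi'$ with two properties. It is $\varphi_\infty$ or is incident with an edge of $G[U]$, and some dual path from $\varphi$ to $\varphi'$ crosses no edge of $G[U]$. To find it, follow the dual tree towards $\varphi_\infty$ and stop before the first edge of $G[U]$. This is a search among $O(|U|)$ preorder intervals. If a face on this dual path has a vertex outside $U$, then all its faces have a vertex in the same component of $G-U$. Hence we can also find the component of $G-U$ containing a given vertex.

**(F3)** Suppose each edge of a rooted tree with $k$ edges carries $O(1)$ weighted intervals. With $\tilde O(k)$ words, we can find in $\tilde O(1)$ time the total weight of the intervals on a root path that contain a given point. This is a two-dimensional range sum. Now $\chi_d$ is constant on a preorder interval of faces and zero elsewhere. So if the tree edges are labelled by darts, we can evaluate $\chi$ for the walk spelled by any path of the tree.

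**Pieces.** Fix an integer $m$ with $1\le m\le\sqrt{\log n}$, and let $K=\lceil n^{1/m}\rceil$. We use a recursive division with few holes [13], with piece sizes $K,K^2,\dots,K^m$. The *boundary* $\partial Q$ of a piece $Q$ consists of the vertices on its holes. The only piece of level $m$ is $G$, whose boundary is empty. We add a level $0$ by giving each level-1 piece one child $Q=\{v\}$, with $\partial Q=\{v\}$, for each of its vertices $v$. We need the following properties.

- Level $i$ has $O(n/K^i)$ pieces. Each is a connected subgraph $Q$ with $|V_Q|=O(K^i)$ and $|\partial Q|=O(K^{i/2})$.
- $G[\partial Q]$ has $O(1)$ components, and every vertex of $Q$ with a neighbour outside $V_Q$ is in $\partial Q$.
- A piece $P$ of positive level has $O(K)$ children, and they cover $V_P$. Let $U_P$ be the union of their boundaries. Then $\partial P\subseteq U_P$, and $V_Q\cap U_P=\partial Q$ for every child $Q$.

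## 3 Representing Paths

In this section we represent paths by $O(m)$ words each, in such a way that their crossing numbers can be evaluated quickly.

### 3.1 Locating a face

Let $T$ be a spanning tree of $G$ with $k$ given vertex-disjoint subtrees. Label each corner at a vertex of a subtree with that subtree. Any two of the subtrees are separated by an edge of $T$, so the labels along the tour have no subsequence $a,b,a,b$. They therefore form at most $2k-1$ runs, where unlabelled corners are ignored.

Call a face *special* if it contains the first corner of a run, or if it has degree three in the smallest subtree of the cotree connecting such faces. Delete from the cotree the $O(k)$ edges incident with special faces.

Each remaining part is either a single special face or is incident with at most two deleted edges. In the latter case, its corners form at most two cyclic intervals of the tour, and no run starts in them. So at most three labels occur in any part. The parts form a tree of maximum degree three, which we can search by centroid edges. This proves the following.

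**Lemma 1.** *Given a spanning tree and $k$ disjoint subtrees, there is a decision tree of size $O(k)$ and depth $O(\log n)$ with this property. For a face $\varphi$, each node asks on which side of a fixed fundamental cycle $\varphi$ lies. The leaf reached lists at most three subtrees, including all those that contain a vertex of $\varphi$.*

### 3.2 Regions

A *region* of a piece $Q$ of level $i$ is the vertex set $C$ of a component of $G-\partial Q$. Regions of different pieces are treated as distinct. There are two kinds.

- An *inner* region is contained in $V_Q$. Its *rank* is $i$, and its *host* is $Q$.
- An *outer* region is disjoint from $V_Q$. Its rank is $2m-i$, and its host is the parent of $Q$.

Every component of $G-C$ contains a component of $G[\partial Q]$, so $G-C$ has $O(1)$ components.

Let $P$ be the host of $C$. The *terminals* of $C$ are the vertices of
$$U_C=U_P\cap(C\cup N(C)).$$
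They include $N(C)$. The *subregions* of $C$ are the components $C'$ of $G[C\setminus U_C]$. Each is a component of $G-U_P$. If $C'$ meets a child of $P$, it is an inner region of that child. Otherwise it is an outer region of $P$. In both cases it has smaller rank than $C$.

The components of $G[U_C]$ are the *walls* of $C$. A wall either contains a component of $G[N(C)]$ or is a component of $G[U_P]$. By (F1), there are therefore $O(K)$ walls.

For $y\in U_C$ and $x\in C\cup N(C)$, let $\pi_C(y,x)$ be the shortest path from $y$ to $x$ whose internal vertices all lie in $C$. For fixed $y$ these paths form a tree $T(C,y)$.

If $x$ is also a terminal, we call $\pi_C(y,x)$ a *basic path* and name it by the triple $(C,y,x)$. A *handle* for a walk is a list of $O(m)$ basic paths and darts whose concatenation is that walk.

Suppose $x$ lies in a subregion $C'$, and $v$ is the last terminal on $\pi_C(y,x)$. Then $v\in N(C')$ and
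$$\pi_C(y,x)=\pi_C(y,v)+\pi_{C'}(v,x). \tag{1}$$
By induction on the rank, every path $\pi_C(y,x)$ has a handle.

### 3.3 Operations on handles

We describe three operations, together with the data stored for a region $C$ with host $P$ and a terminal $y$.

**Prefix.** This operation returns a handle for the first $j$ darts of a basic path. For every terminal $v$ we store the length of $\pi_C(y,v)$, which includes its number of darts. We also store the preceding terminal on this path, with jump pointers. A binary search finds the two consecutive terminals between which position $j$ falls. They are joined by a dart or by a basic path of smaller rank, on which we recurse. The time is $O(m\log n)$.

By binary search with Prefix, we can find where two root paths of a tree part, given their handles. Hence we can make comparisons in its tour.

**Path.** This operation returns a handle for $\pi_C(y,x)$. We may assume that $x$ is not a terminal, and we find its subregion $C'$ by (F2). By (1), it remains to find $v$.

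The parent edges in $T(C,y)$ of the vertices of $C'$ form disjoint trees rooted in $N(C')$, one for each vertex that occurs as $v$. Add a spanning tree of each component of $G-C'$. The result is a spanning forest with $O(1)$ components, which we complete to a spanning tree with $O(1)$ edges. We store the decision tree of Lemma 1 for this spanning tree and the rooted trees just described. Applied to a face $\varphi$ at $x$, it gives at most three candidates for $v$. We evaluate (1) recursively for each and keep the shortest result.

We must be able to answer the questions of the decision tree. After cancelling opposite darts, each fundamental cycle is a sum of $O(1)$ terms of three types:

- single darts;
- paths $\pm\pi_{C'}(\cdot,\cdot)$, whose handles we store;
- walks inside a component $B$ of $G-C'$ that are closed or have both ends in $N(C')$.

We drop a closed walk of the third type. We replace any other such walk by the path with the same ends in a fixed spanning tree of $G[N(C')\cap B]$, which exists by (F1) and is handled by (F3). Each change adds a closed walk inside $B$. Such a walk has the same value of $\chi$ on all faces with a vertex in $C'$, and we store that value. Thus a question requires the evaluation of $\chi$ for $O(m)$ basic paths of smaller rank.

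By (F1), the data for all subregions take $\tilde O(|U_C|)$ words for each $y$.

**Cross.** This operation evaluates $\chi_\gamma(\varphi)$ for a basic path $\gamma=\pi_C(y,v)$. We replace $\gamma$ by a walk that is easy to evaluate, and then correct the error.

Fix a rooted spanning tree in each wall, and let $r$ be the root of the wall containing $v$. Each excursion of $\pi_C(y,r)$ outside $V_P$ passes through an outer region $C'$ of $P$. Since $P$ is connected, so is $G-C'$. By (F1), the ends of the excursion then lie in the same wall. Replace each excursion by the path between its ends in the tree of that wall, and call the resulting walk $\alpha$. Let $\beta$ be the path from $r$ to $v$ in the tree of their wall. Then
$$\Gamma=\gamma-\beta-\alpha$$
is a closed walk in $G[C\cup N(C)]$, and $\chi_\gamma=\chi_\alpha+\chi_\beta+\chi_\Gamma$.

Fact (F3) gives $\chi_\beta$. For fixed $r$, the paths $\pi_C(y,r)$ form a tree directed towards $r$, with at most $|U_C|$ distinct excursions. So the walks $\alpha$ for all $y$ are spelled by one tree with $O(|C\cap V_P|+|U_C|^2)$ edges, and (F3) gives $\chi_\alpha$.

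For $\chi_\Gamma$, extend $T(C,y)$ arbitrarily to a spanning tree of $G$. The walk $\Gamma$ is the sum of the fundamental cycles of its non-tree darts, and all of these darts belong to $G[U_C]$. The contribution of one such dart to $\chi_\Gamma(\psi)$ is a step function, with two steps, of the tour position of a corner of $\psi$. It therefore depends only on the position of that corner among the $O(|U_C|)$ darts of $G[U_C]$.

For each $y$ and each wall, we store the total contribution of $\alpha$ as a table indexed by this position. For each $y$, we store the contributions of the darts of the wall trees using (F3). This gives the contribution of $\beta$.

It remains to find the position of a corner of $\varphi$. Suppose first that $\varphi$ has no vertex in $C\cup N(C)$. Then we replace it by the face $\varphi'$ of (F2) with $U=N(C)$, which does not change $\chi_\Gamma$. If $\varphi'=\varphi_\infty$, the value is $0$. In all other cases the face has a vertex $x\in C\cup N(C)$. We obtain $\pi_C(y,x)$ by Path and do a binary search in the tour.

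**Bounds.** Cross for $C$ calls Path for $C$ once. Path for $C$ makes $\tilde O(1)$ calls to operations of smaller rank. There are at most $2m$ ranks, so each operation takes $(\log n)^{O(m)}$ time.

A region uses $\tilde O(K|U_C|^2+K|C\cap V_P|)$ words. Consider the inner regions, or the outer regions, of one piece, and let their host $P$ have level $i+1$. By (F1), their terminal sets have total size $O(|U_P|)=O(K^{1+i/2})$. So together they use $\tilde O(K^{i+3})$ words. For each $i$ there are $O(n/K^i)$ such families of regions. Summing over all regions gives
$$\sum_C \bigl(K|U_C|^2+K|C\cap V_P|\bigr)=\tilde O(nK^3). \tag{2}$$

Finally, we can test whether a vertex $x$ lies on a basic path $\pi_C(y,v)$. We check that $x\in C\cup N(C)$, find the number $j$ of darts of $\pi_C(y,x)$, and inspect position $j$. We summarize.

**Lemma 2.** *With $\tilde O(nK^3)$ words, each of the following takes $(\log n)^{O(m)}$ time:*

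1. *finding a handle for $\pi_C(y,x)$;*
2. *computing, from a handle for $\gamma$, its length or a value $\chi_\gamma(\varphi)$;*
3. *deciding whether a path given by a handle contains a given vertex, and if so, finding a handle for the prefix ending there;*
4. *comparing two corners or darts in the tour of a tree, given handles for their root paths.*

## 4 Computing a Distance

We now describe the oracle. It follows the replacement path from one separator to the next, and the main task is to find where the path first meets the next separator.

### 4.1 The course of a query

Fix $f$, which is a vertex or the symbol $\emptyset$. A *call* $(P,u,x)$, where $u\in U_P$ and $u\ne f$, must return a handle for $\rho_f(u,x)$. A query starts with the call $(P,s,t)$, where $P$ is a level-1 piece containing $s$.

If $f\in V_P$, let $Q$ be a child of $P$ containing $f$, and put $P'=Q$. Otherwise let $Q=P$, and let $P'$ be the parent of $P$. If $u\in\partial Q$, we pass on to the call $(P',u,x)$.

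If $u\notin\partial Q$, let $C$ be the region of $Q$ containing $u$. It is outer in the first case and inner in the second. In both cases,
$$u\in U_C\cap C\quad\text{and}\quad f\notin C.$$
If $Q=\{f\}$ or $Q=G$, the answer is $\pi_C(u,x)$.

Otherwise put $Y=N(C)$, which is a subset of $U_{P'}$. For $y\in Y$ write $X(y)=\pi_C(u,y)$. The *colour* of a path starting at $u$ is its first vertex in $Y$, if there is one. If $\rho_f(u,x)$ has no colour, it equals $\pi_C(u,x)$. If it has colour $y$, then
$$\rho_f(u,x)=X(y)+\rho_f(y,x),$$
where the second part is empty if $y=x$.

To *try* $y$ is to form this walk using the call $(P',y,x)$. Trying $y=f$ produces nothing unless $x=f$. No walk so formed has $f$ as an internal vertex. It therefore suffices to try a set of vertices that includes the colour, to add $\pi_C(u,x)$ if $x\in C$, and to return the shortest result.

The pieces in a chain of calls ascend until they contain $f$ and then descend. So the recursion has depth at most $2m$. In particular, *every path $\rho_f(s,t)$ has a handle*, and we may store such paths during preprocessing in $O(m)$ words each.

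For the rest of the construction we fix $C$ and $u\in U_C\cap C$, and we store $\tilde O(K|Y|)$ words for this pair. Let $T$ be the shortest path tree of $G$ rooted at $u$. Let $D(v)$ be the set of descendants of $v$ in $T$, including $v$. The *class* of $y\in Y$ consists of the vertices whose path in $T$ has colour $y$. It is either empty or equal to $D(y)$.

We apply Lemma 1 to $T$ and the classes. For each non-tree edge used by the decision tree, we store handles for the root paths of its two ends. Lemma 2 then answers the questions, and only three colours have to be tried. This completes the case $f=\emptyset$. We can now get a handle for any shortest path in $(\log n)^{O(m)}$ time.

### 4.2 Grouping the failures

Let $f\notin C$ be a vertex. We compute $\rho_\emptyset(u,x)$ and return it unless $f$ is an internal vertex of it. So assume that $x\in D(f)$. Since $f\notin C$, the vertex $f$ belongs to the class of some $y_0\in Y$.

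For $v\notin D(f)$, and also for $v=f$, the path $\rho_f(u,v)$ is the path in $T$. Hence $\rho_f(u,x)$ follows $T$ to a vertex outside $D(f)$, enters $D(f)$, and stays there. Its colour, if any, is therefore one of the following:

- the vertex $y_0$;
- a vertex of $Y\cap D(f)$;
- a vertex whose class is adjacent to $D(f)$.

For each class, list in tour order the darts leading from it to other classes, and label each with the class of its head. The labels have no subsequence $a,b,a,b$. To see this, contract the class to one vertex. The tour order becomes the cyclic order around that vertex, and two disjoint connected subgraphs cannot be attached to it alternately. By planarity, only $O(|Y|)$ pairs of classes are adjacent. So all the lists together have $O(|Y|)$ runs.

Put a *mark* on the first dart of each run, and on one dart leaving each vertex of $Y$. Let $\mu(v)$ be the number of marks with tail in $D(v)$. Among the runs that have a dart with tail in $D(v)$, at most one starts elsewhere. Hence, for $v$ in the class of $y_0$, all failures in $D(v)$ together give rise to at most $\mu(v)+1$ colours other than $y_0$.

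We store the marks in tour order, with handles for their root paths. A binary search locates the interval of $D(f)$ among them. If $\mu(f)=0$, we try $y_0$ and the label of the run in progress, and we are done.

In each class, decompose the subtree $\{v:\mu(v)>0\}$ into heavy paths [17], always continuing to a child with largest $\mu$. Every mark lies below the tops of $O(\log n)$ heavy paths. If $\mu(f)>0$, we find the heavy path $H$ containing $f$ by climbing from a mark in $D(f)$ and comparing depths. On $H$, "above" means closer to the root.

For a heavy path $H$ in the class of $y_0$, consider all paths
$$\rho_g(u,v)\quad\text{with } g\in V_H\setminus C \text{ and } v\in D(g). \tag{3}$$
Let $L$ be the set of their colours other than $y_0$. By the above, the sets $L$ of all heavy paths have total size $O(|Y|\log n)$.

For $z\in L$, let $\operatorname{top}(z)$ be the highest vertex of $H$ on any path (3) of colour $z$. If no such path meets $H$, we regard $\operatorname{top}(z)$ as lying below all of $H$. Otherwise, we choose a path (3) of colour $z$ through $\operatorname{top}(z)$ and store a handle for its prefix $\lambda_z$ ending there.

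The failure $g$ of the chosen path lies strictly above $\operatorname{top}(z)$. Indeed, a path $\rho_g(u,v)$ that meets $H$ at or above $g$ follows $T$ up to that point, and so has colour $y_0$.

### 4.3 Comparing with an unknown path

Fix $H$ and $f\in V_H\setminus C$. Call a vertex $x$ *relevant* if $x\in D(f)$ and the path $\rho=\rho_f(u,x)$ has a colour $y^*\ne y_0$. Then $y^*\in L$. We show how to get information about $y^*$ without knowing $\rho$.

Fix a corner at $u$, with face $\varphi_u$, and let $\varphi$ be a face at $x$. Extend the ends of $\rho$ into $\varphi_u$ and $\varphi$, and push the resulting curve slightly to its left. For a walk $\gamma$, let $\kappa(\gamma)$ be the signed number of its crossings with this curve. Only darts with an end on $\rho$ contribute.

Put $h(\gamma)=\chi_\gamma(\varphi)-\chi_\gamma(\varphi_u)$, which we can compute from a handle. The functions $\kappa$ and $h$ agree on closed walks. Hence
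$$\kappa(\gamma)-\kappa(\gamma')=h(\gamma)-h(\gamma')\quad\text{if $\gamma$ and $\gamma'$ have the same ends.} \tag{4}$$

The vertices of $Y$ are leaves of $T(C,u)$. Order them by a walk around this tree, starting at the fixed corner. For $z\in Y\setminus\{y^*\}$, let $\ell(z)=1$ if $X(z)$ leaves $X(y^*)$ to the left, and let $\ell(z)=0$ otherwise. Thus $\ell(z)$ tells whether $z$ comes before or after $y^*$.

Call a path from $u$ *compatible* if it meets $\rho$ only in a common prefix. Only the dart by which such a path leaves $\rho$ can contribute to $\kappa$. For $z\neq y^*$ this gives
$$\kappa(\gamma)=\ell(z) \tag{5}$$
whenever $\gamma$ is compatible and either begins with $X(z)$ or is a prefix of $X(z)$ whose end is not on $\rho$.

Now let $z\in L\setminus\{y^*\}$. Suppose that $\operatorname{top}(z)$ is at or above $f$, or strictly above $\operatorname{top}(y^*)$. Let $c$ be the lower of $f$ and $\operatorname{top}(z)$. Then $\rho$ contains no vertex of the path in $T$ from $y_0$ to $c$. For vertices at or above $f$, this holds because $y^*\ne y_0$. For the others, it holds by the definition of $\operatorname{top}(y^*)$.

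Let $\lambda$ be $\lambda_z$, cut off at $f$ if it contains $f$. Its end $b$ is $f$ or $\operatorname{top}(z)$, so $b$ is not on $\rho$.

We claim that $\lambda$ is compatible. Let $g$ be the failure that defines $\lambda_z$. It lies above $\operatorname{top}(z)$, so it is not on $\rho$. If $v$ is a common vertex of $\lambda$ and $\rho$, then their prefixes ending at $v$ are $\rho_g(u,v)$ and $\rho_f(u,v)$. Neither has $f$ or $g$ as an internal vertex, so neither is longer than the other. By uniqueness they coincide, which proves the claim.

The tree path $\rho_\emptyset(u,b)$ is also compatible. Its prefix $X(y_0)$ equals $\rho_f(u,y_0)$, and its remainder avoids $\rho$. By (4) and (5),
$$\ell(z)-\ell(y_0)=h(\lambda)-h(\rho_\emptyset(u,b)).$$
The right-hand side can be computed from $z$, $f$ and $x$ alone. We have shown the following.

**Lemma 3.** *Let $x$ be relevant with colour $y^*$, and let $z\in L\setminus\{y^*\}$. If $\operatorname{top}(z)$ is at or above $f$, or strictly above $\operatorname{top}(y^*)$, then $\ell(z)-\ell(y_0)$ can be computed in $(\log n)^{O(m)}$ time without knowing $y^*$.*

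### 4.4 Finding the colour

Write $L=\{z_1,\dots,z_k\}$, sorted by $\operatorname{top}$ with the highest first. Let $j$ be the number of colours whose top is at or above $f$.

For certain indices $i\ge j$ we define a procedure $A_i(x)$ that accepts any vertex $x$. It tries some colours and returns the shortest walk found. It will satisfy the following guarantee.

> $A_i(x)$ returns $\rho_f(u,x)$ if this path has colour $y_0$, or if $x$ is relevant with colour in $\{z_1,\dots,z_i\}$.

For other inputs it runs within the same time bound, and it skips any step whose data are undefined. Wrong guesses are harmless, since they produce only valid walks. The procedure we need is $A_k$.

**The first procedure.** $A_j$ tries $y_0$. Then, for each of the two possible values of $\ell(y_0)$, it does a binary search over $\{z_1,\dots,z_j\}$ in the order of $Y$. It uses Lemma 3 for the comparisons and tries every vertex that it probes.

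If $y^*$ is in this set, then the search with the correct value of $\ell(y_0)$ moves towards $y^*$ until it probes it. A persistent search tree of size $\tilde O(k)$ provides the sorted sets for all $j$.

**Adding a group of colours.** For $0<i<k$, let $K^a$ be the largest power of $K$ dividing $i$. Let $i^+$ be the next multiple of $K^{a+1}$ after $i$, or $k$ if that is smaller. Put $0^+=k$. Then
$$\sum_i (i^+-i)=O(mKk), \tag{6}$$
and the sequence $j,j^+,j^{++},\dots$ reaches $k$ in at most $m+1$ steps. For $i\geq j$, we obtain $A_{i^+}$ from $A_i$ using $\tilde O(i^+-i)$ words that do not depend on $f$.

Let $M=\{z_{i+1},\dots,z_{i^+}\}$. Let $\sigma$ be the set of vertices of $V_H\setminus C$ strictly above $\operatorname{top}(z_{i+1})$. Since $i\ge j$, we have $f\in\sigma$.

Add a penalty, larger than the total weight of $G$, to every dart leaving a vertex of $\sigma$. Let $S$ be the resulting shortest path tree rooted at $u$, and let $\gamma_v$ be its path to $v$. These paths need not be replacement paths, so we may have no handles for them.

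Call $v$ *clean* if $\gamma_v=\rho_g(u,v)$ for some $g\in\sigma$. Ancestors in $S$ of clean vertices are clean, and $\gamma_v$ has a handle when $v$ is clean. If $\rho_f(u,v)$ has no internal vertex in $\sigma$, then it equals $\gamma_v$. This has two consequences.

**(a)** Let $x$ be relevant with colour $y^*\in M$. Then $\rho=\rho_f(u,x)$ avoids $\sigma$, by the definition of $\operatorname{top}(y^*)$. So $\rho=\gamma_x$, and all vertices of $\rho$ are clean.

**(b)** Let $p$ be unclean. Then $\rho_f(u,p)$ has an internal vertex in $\sigma$. Since $\sigma\cap C=\emptyset$, this path has a colour $z$. Suppose that $z\ne y_0$. A path of $T$ through a vertex of $\sigma$ has colour $y_0$, so $\rho_f(u,p)$ is not a path of $T$, and hence $p\in D(f)$. Thus $p$ is relevant. Moreover, $\operatorname{top}(z)$ is strictly above $\operatorname{top}(z_{i+1})$, so $z\in\{z_1,\dots,z_i\}$. Whether or not $z=y_0$, it follows that $A_i(p)$ returns $\rho_f(u,p)$.

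For $y\in M$, the vertices whose path in $S$ has colour $y$ form a subtree of $S$, possibly empty. We store the decision tree of Lemma 1 for $S$ and these disjoint subtrees.

Each question concerns a non-tree edge $ab$ and the closed walk
$$\Gamma=\gamma_a+(a,b)-\gamma_b .$$
We store $\chi_\Gamma(\varphi_u)$. For each of $\gamma_a$ and $\gamma_b$, we store a handle for its prefix up to the first unclean vertex, or for the whole path if there is none. Such a prefix is a replacement path followed by at most one dart, so the handle exists.

The procedure $A_{i^+}(x)$ runs $A_i(x)$. It also runs the decision tree on a face $\varphi$ at $x$ and tries the colours that it outputs. By (a), the guarantee holds if the questions are answered correctly whenever $x$ is relevant with colour $y^*\in M$. Assume that $x$ is such a vertex. Since $\chi_\Gamma(\varphi)=\chi_\Gamma(\varphi_u)+\kappa(\Gamma)$, we must compute $\kappa(\Gamma)$.

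First, let $\gamma$ be any walk from $u$ to an unclean vertex $p$, given by a handle. We show how to compute $\kappa(\gamma)-\ell(y_0)$. By (b), the call $A_i(p)$ gives $\rho_f(u,p)$ and its colour $z$, and $z\ne y^*$. This path is compatible, because it and $\rho$ are shortest paths under the same failure. By (4) and (5),
$$\kappa(\gamma)-\ell(y_0)=\bigl(\ell(z)-\ell(y_0)\bigr)+h(\gamma)-h(\rho_f(u,p)). \tag{7}$$
The first term on the right is $0$ if $z=y_0$. Otherwise $\operatorname{top}(z)$ is strictly above $\operatorname{top}(y^*)$ by (b), and Lemma 3 provides the term.

Next, let $v\in\{a,b\}$ be unclean, and let $p$ be the first unclean vertex of $\gamma_v$. The part of $\gamma_v$ from $p$ onwards consists of unclean vertices, so it avoids $\rho$ by (a). Hence $\gamma_v$ has the same value of $\kappa$ as its stored prefix, and (7) gives $\kappa(\gamma_v)-\ell(y_0)$.

There are now three cases.

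1. *Both $a$ and $b$ are clean.* We have handles for $\gamma_a$ and $\gamma_b$, and we evaluate $\chi_\Gamma(\varphi)$ directly.
2. *Both are unclean.* The edge $ab$ avoids $\rho$, so $\kappa(\Gamma)=\kappa(\gamma_a)-\kappa(\gamma_b)$.
3. *Exactly one is unclean, say $a$.* Then $\kappa(\Gamma)=\kappa(\gamma_a)-\kappa(\gamma_b+(b,a))$. The walk $\gamma_b+(b,a)$ has a handle and ends at an unclean vertex, so (7) applies to it.

In the last two cases the unknown value $\ell(y_0)$ cancels. Each question is thus answered with at most two calls to $A_i$. This completes the construction and gives our main result.

**Theorem 1.** *Let $G$ be an $n$-vertex planar digraph with real edge weights and no negative cycle, and let $1\le m\le\sqrt{\log n}$ be an integer. An exact distance sensitivity oracle for $G$ with size $\tilde O(n^{1+3/m})$ and query time $(\log n)^{O(m^2)}$ can be constructed deterministically in polynomial time. In particular, there are such oracles with*

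- *size $O(n^{1+\varepsilon})$ and polylogarithmic query time, for every fixed $\varepsilon>0$;*
- *size $n^{1+o(1)}$ and query time $n^{o(1)}$.*

*Proof.* Correctness was shown above. The sets $L$ for a pair $(C,u)$ have total size $\tilde O(|Y|)$, so by (6) the pair uses $\tilde O(K|Y|)$ words. Since $Y\subseteq U_C$ and $u\in U_C$, equation (2) bounds the total size by $\tilde O(nK^3)$. Every stored item is obtained from polynomially many shortest path trees, so the construction takes polynomial time.

The procedure $A_j$ makes $O(\log n)$ recursive calls. The procedure $A_{i^+}$ makes $O(\log n)$ calls to $A_i$ and at most three further recursive calls. Hence each call $(P,u,x)$ makes $(\log n)^{O(m)}$ recursive calls and does $(\log n)^{O(m)}$ other work. The recursion has depth at most $2m$, which gives the query time.

For the first special case, take $m=\lceil 4/\varepsilon\rceil$. For the second, take $m=\lceil(\log n/\log\log n)^{1/3}\rceil$. Then both the size divided by $n$ and the query time are $2^{O(\log^{2/3}n\,(\log\log n)^{1/3})}$. □

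## 5 Finding a Replacement Path

A query produces a handle for $\rho_f(s,t)$, and Theorem 1 uses only its length. To output the path, we expand the basic paths of the handle.

For a basic path $\pi_C(y,v)$, the pointers stored for Prefix list its terminals in constant time each. Consecutive terminals are joined by a dart or by a basic path of smaller rank, which we expand recursively. The recursion has depth at most $2m$, and the subpaths at any one depth share no dart. So the expansion takes $O(m)$ time per dart.

If the reported distance is finite, the path uses no dart of weight $W$. Undoing the subdivisions then gives a path of the input graph, and we obtain the following.

**Theorem 2.** *If the oracle of Theorem 1 reports a finite distance, it can output a shortest path avoiding the failed vertex or edge in $O(m)$ additional time per edge of the path. For the oracle of size $O(n^{1+\varepsilon})$, this is constant time per edge.*

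## 6 Concluding Remarks

Exact distances under one failure in a planar digraph can be reported in polylogarithmic time from $O(n^{1+\varepsilon})$ space, where essentially quadratic space was needed before. This settles the question of [6]. Up to factors $n^{o(1)}$, there is no tradeoff between size and query time.

Three questions remain. Our preprocessing is polynomial but not almost linear, and we do not know whether it can match the bound of [15] for oracles without failures. We do not obtain size $n^{1+o(1)}$ and polylogarithmic query time at once. Finally, Lemma 3 relies on there being only one failure, so two or more failures appear to need a further idea.
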